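\documentclass[a4paper]{amsart}
\usepackage{enumerate,amssymb,amsmath,amsthm}

\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\begin{document}

\title[Monotonicity of entropy]{Monotonicity of entropy for surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Forcing bounds from below the entropy at which periodic orbits can appear in a family of surface diffeomorphisms. It is shown that there are no further entropy barriers: in each mapping class of a closed oriented surface, relative to any finite set, the $C^\infty$ diffeomorphisms whose topological entropy lies in a given open interval form a path connected set. This is a two-dimensional form of Milnor's monotonicity conjecture. The main step is to deform an arbitrary diffeomorphism, with an arbitrarily small rise in entropy, until none of its Lyapunov exponents is appreciably larger in modulus than its entropy.
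\end{abstract}

\maketitle

\section{Introduction}

By what routes can a simple map be deformed into a complicated one? For surfaces, most of what is known takes the form of obstructions. The braid type of one periodic orbit {\em forces} others~\cite{Boy}, and this restricts the order in which orbits can be born. De~Carvalho and Hall~\cite{dCH2} determined the forcing order along infinite families of orbits of Smale's horseshoe, and obtained from it lower bounds for the topological entropy at which a given orbit can be present. Such bounds all have the same source: a diffeomorphism has at least the entropy of its mapping class relative to any finite invariant set.

This paper treats the converse problem. Can every diffeomorphism be reached from the simplest ones in its mapping class without passing through maps more complicated than itself? Or are there barriers, invisible to forcing, which make the entropy rise and fall again along every route?

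In dimension one this is the question behind Milnor's {\em monotonicity conjecture}~\cite{Mil}, that the level sets of entropy are connected in spaces of real polynomials. After the quadratic and cubic cases~\cite{MT,MTr}, it was proved by Bruin and van Strien~\cite{BvS}. In dimension two the evidence points both ways. Kan, Ko\c{c}ak and Yorke~\cite{KKY} showed that dissipative families destroy as well as create periodic orbits near every non-degenerate homoclinic tangency. Pruning theory~\cite{dC,dCH1}, on the other hand, removes dynamics in a controlled way, and Collins~\cite{Col} constructed diffeomorphisms of almost minimal entropy relative to homoclinic tangles. These constructions work with combinatorial models, and do not give smooth deformations of a general diffeomorphism with control of the entropy.

The answer given here is that there are no barriers. {\em In any mapping class, the $C^\infty$ diffeomorphisms with entropy in a given open interval form a path connected set} (Theorem~\ref{thm:main}). Consequently any two isotopic diffeomorphisms are joined by a smooth arc along which the entropy is monotone up to an arbitrarily small error. No hyperbolicity, dissipation or genericity is assumed.

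\bigskip

The second result of the paper, on which the first depends, is a smooth counterpart of the constant slope models of Parry~\cite{Par} and Milnor and Thurston~\cite{MT}. A diffeomorphism of entropy less than~$c$ can be deformed, through diffeomorphisms of entropy less than~$c$, into one which is $e^c$-bi-Lipschitz for some Riemannian metric (Theorem~\ref{thm:flat}). At that point the problem can be handed over to Teichm\"uller theory.

The deformation slides points along the expanding direction of those long orbit segments whose expansion is almost maximal. It is $C^0$-small but not $C^1$-small, so that the continuity of entropy is of no help, and the main difficulty is to show that it creates no horseshoes near tangencies. This is done with Yomdin's method~\cite{Yom}. The principle that a curve can only acquire local complexity while it is failing to expand is taken from Buzzi, Crovisier and Sarig~\cite{BCS} and Burguet~\cite{Bur}, and the coordinates used are a version of Shilnikov's cross form. Deformations which lower the Lyapunov exponents of volume for Anosov diffeomorphisms appear in~\cite{BKR}. The Teichm\"uller theory follows Bers~\cite{Bers}; the analogue for Outer space of one of the lemmas is a theorem of Francaviglia and Martino~\cite{FM}.

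The restriction to open intervals should be stressed. It is not proved that individual level sets are connected, nor that periodic orbits can be created monotonically, and nothing is claimed about special families such as the H\'enon family.

\bigskip

Section~\ref{sec:background} collects the facts needed to read the results, which are stated in Section~\ref{sec:results}. Three independent tools are prepared in Section~\ref{sec:tools}. Theorem~\ref{thm:flat} is proved in Section~\ref{sec:flat}, and the main theorem in Section~\ref{sec:proof}. Section~\ref{sec:applications} applies it to the creation of horseshoes.

\section{Surface diffeomorphisms: entropy and stretching}
\label{sec:background}

\subsection{Mapping classes and entropy}
Throughout, $M$ is a closed connected oriented surface and $P\subset M$ is a finite set, possibly empty. The orientation-preserving $C^\infty$ diffeomorphisms with $f(P)=P$ form a group $\Diff(M,P)$, which is given the $C^\infty$ topology. A {\em mapping class}~$\alpha$ is one of its path components, and an {\em arc} is a continuous path in it. Arcs in open subsets can always be made smooth. The pair $(M,P)$ is {\em exceptional} if $M\setminus P$ has non-negative Euler characteristic.

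Topological entropy is denoted by $h(f)$. The entropy $h(\alpha)$ of a mapping class is the logarithm of the largest stretch factor of its pseudo-Anosov components, or zero if there are none. Every $f\in\alpha$ has $h(f)\ge h(\alpha)$~\cite{FLP}.

Regard $M$ as a submanifold of some $\R^q$. Given an integer~$r\ge1$, a curve $\psi:[0,1]\to\R^q$ has {\em size at most~$\eta$} if its derivatives of orders $1,\dots,r$ are bounded by~$\eta$. The following results will be used.

\begin{thm}
\label{thm:known}
Let $f\in\Diff(M,P)$.
\begin{enumerate}[a)]
\item Entropy is continuous on $\Diff(M,P)$. If $h(f)>a\ge0$, then $f$ has an invariant Cantor set of entropy greater than~$a$ {\rm\cite{Kat,New2,Yom}}.
\item For each $\eps>0$ and each sufficiently large~$r$ there is~$C$ such that $\len(f^k\psi)\le Ce^{(h(f)+\eps)k}$ for all $k\ge0$ and all curves $\psi$ in~$M$ of size at most~$1$ {\rm\cite{Yom,Gro}}.
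\item $h(f)\le\sup_\gamma\limsup_{t\to\infty}\frac1t\log\len(f^t\gamma)$, where $\gamma$ ranges over smooth embedded curves {\rm\cite{New1}}.
\item If $f$ has quasiconformal dilatation at most $e^{2c}$ for some smooth conformal structure, then $h(f)\le c$.
\end{enumerate}
\end{thm}

Part d) is Ruelle's inequality~\cite{Rue} applied to $f$ and $f^{-1}$, since the two Lyapunov exponents of any measure differ by at most~$2c$.

\subsection{Lyapunov exponents}
Write
\[\Lambda(f)=\lim_{k\to\infty}\frac1k\log\max_x\|Df^k(x)\|\ge0.\]
This is the largest Lyapunov exponent of an ergodic measure of~$f$.

\begin{lem}
\label{lem:metric}
If $a>\Lambda(f)$ and $b>\Lambda(f^{-1})$, then there is a smooth Riemannian metric for which $\|Df\|<e^a$ and $\|Df^{-1}\|<e^b$.
\end{lem}
\begin{proof}
Decrease $a$ and $b$ slightly, start with any metric~$g$, and take
$\sum_{k=0}^Le^{-2ak}(f^k)^*g+\sum_{k=1}^Le^{-2bk}(f^{-k})^*g$ with $L$ large.
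\end{proof}

\section{Statement of results}
\label{sec:results}

\begin{thm}
\label{thm:main}
Let $\alpha$ be a mapping class of $(M,P)$, and let $I$ be an open interval which meets $(h(\alpha),\infty)$. Then
\[\{f\in\alpha\,:\,h(f)\in I\}\]
is non-empty and path connected.
\end{thm}

For all other open intervals the set is empty. Theorem~\ref{thm:main} is deduced from the next two results.

\begin{thm}[Flattening]
\label{thm:flat}
Let $f\in\Diff(M,P)$ have $h(f)<c$. Then $f$ is joined, by an arc of diffeomorphisms of entropy less than~$c$, to a diffeomorphism~$F$ which satisfies $\|DF\|<e^c$ and $\|DF^{-1}\|<e^c$ for some smooth Riemannian metric. The arc can be chosen in any $C^0$ neighbourhood of~$f$.
\end{thm}

Let $\cQ_c(\alpha)$ be the set of $f\in\alpha$ whose dilatation is less than $e^{2c}$ for some smooth conformal structure on~$M$, the same structure being used in the domain and the range.

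\begin{thm}
\label{thm:qc}
If $c>h(\alpha)$ then $\cQ_c(\alpha)$ is non-empty and path connected.
\end{thm}

The connection with monotonicity is made as follows.

\begin{defn}
An arc $\{f_t\}$ is {\em $\eps$-monotone} if $h(f_s)\le h(f_t)+\eps$ whenever $s\le t$.
\end{defn}

\begin{cor}
\label{cor:monotone}
Let $f_0,f_1\in\alpha$ with $h(f_0)\le h(f_1)$. For every $\eps>0$ there is a smooth $\eps$-monotone arc from $f_0$ to $f_1$.
\end{cor}
\begin{proof}
By continuity of entropy there are $f_0=g_0,g_1,\dots,g_k=f_1$ in~$\alpha$ with $0\le h(g_{i+1})-h(g_i)<\eps/3$. Use Theorem~\ref{thm:main} to join $g_i$ to $g_{i+1}$ with the entropy confined to $(h(g_i)-\eps/3,\,h(g_{i+1})+\eps/3)$.
\end{proof}

\section{Curves, sources, and Teichm\"uller space}
\label{sec:tools}

\subsection{Cutting curves into pieces}
An {\em $\eta$-piece} of a curve is a parameter interval on which, after affine reparameterization by $[0,1]$, the curve has size at most~$\eta$. Subintervals of $\eta$-pieces are $\eta$-pieces, so covers by pieces can and will be taken to have disjoint interiors. Constants $C_r$ depend only on~$r$.

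\begin{lem}
\label{lem:cut}
Let $\psi$ have size at most $A\eta$, where $A\ge1$.
\begin{enumerate}[a)]
\item $[0,1]$ is covered by $C_r(A^{1/r}+\len(\psi)/\eta)$ $\eta$-pieces.
\item If $\psi=(\psi_1,\psi_2)$ and $K\ge1$, then the set on which $|\psi_2'|\le K|\psi_1'|$ is covered by $C_r((AK)^{1/r}+K\len(\psi_1)/\eta)$ $\eta$-pieces.
\end{enumerate}
\end{lem}
\begin{proof}
Take $K=1$ for~a). Cut $[0,1]$ into $\lceil(2AK)^{1/r}\rceil$ equal intervals. On each of them, after reparameterization, $\psi$ differs from its Taylor polynomial $p$ of degree $r-1$ by a curve of size at most $\eta/2K$. All norms on the space of such polynomials are equivalent, so an interval on which $p$ has length at most $\eta/C_r$ is an $\eta$-piece of~$\psi$. This gives~a).

For b), the inequality implies $|p_2'|^2\le2K^2|p_1'|^2+2\eta^2$. This defines a union of at most $2r$ intervals, on which the length of $p$ is at most $3K\len(\psi_1)+4\eta$. Cut these intervals as before.
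\end{proof}

\begin{lem}
\label{lem:far}
Let $f\in\Diff(M,P)$ and $\eps>0$. For each sufficiently large~$r$ there are $\eta_0>0$ and $C$ such that, if $\gamma$ is a curve in~$M$ covered by $Q$ $\eta_0$-pieces, then for all $j,k\ge0$
\[\len(f^{j+k}\gamma)\le Ce^{\eps j+(h(f)+\eps)k}\Bigl(Q+\sum_{i=0}^j\len(f^i\gamma)\Bigr).\]
\end{lem}
\begin{proof}
Let $L=\max\|Df\|$. Take $r$ with $L^{1/r}<e^{\eps}$ for which Theorem~\ref{thm:known}~b) holds, and then $l$ with $C_r(2L^l)^{1/r}\le e^{\eps l}$. By the chain rule, if $\eta_0\le1$ is small then $f^l$ sends curves of size at most $\eta_0$ to curves of size at most $2L^l\eta_0$. When $l$ divides $j$, Lemma~\ref{lem:cut}~a) and induction cover $f^j\gamma$ by $e^{\eps j}(Q+C\sum_{i\le j}\len(f^i\gamma))$ $\eta_0$-pieces. Apply Theorem~\ref{thm:known}~b) to each. Other values of $j$ only affect the constant.
\end{proof}

\subsection{Weakening sources}

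\begin{lem}
\label{lem:sources}
Let $\Lambda=\Lambda(f)$ and $\zeta>0$. In any $C^0$ neighbourhood of~$f$ there is an arc of constant entropy from $f$ to a diffeomorphism $\tilde f$ with $\Lambda(\tilde f^{\pm1})\le\Lambda(f^{\pm1})$ and
\[|\det D\tilde f^k|\le Ce^{(\Lambda+\zeta)k}\qquad\text{for some $C$ and all }k\ge0.\]
\end{lem}
\begin{proof}
Take a metric with $\|Df\|\le e^{\Lambda+\zeta/4}$. An ergodic measure for which the integral of $\log|\det Df|$ exceeds $\Lambda+\zeta/2$ gives $\log\|Df^{-1}\|$ an integral less than $-\zeta/4$. By Pliss's lemma~\cite{Pli}, it has a typical point along whose backward orbit the product of the first $k$ norms $\|Df^{-1}\|$ is at most $e^{-k\zeta/5}$ for every~$k$. The measure is therefore carried by a periodic source, whose basin contains a ball of radius depending only on $f$ and~$\zeta$. Hence there are only finitely many such measures.

Consider one of these sources, of period $k$ and with exponents $\chi^+\ge\chi^->\zeta/4$, and let $\delta=\zeta/24$. There are coordinates centred at one of its points in which $|f^k(x)|\ge e^{k(\chi^--2\delta)}|x|$ on a small ball~$U$. Precompose $f$ with an isotopy of radial maps $x\mapsto\phi(|x|)x$ supported in~$U$, where $\phi$ is non-decreasing, $e^{-k(\chi^--3\delta)}\le\phi\le1$, and the lower bound is attained near~$0$ at the end of the isotopy. The ball $U$ stays in the basin of the source, so no other ergodic measure is affected. The exponents of the source become $\chi^+-\chi^-+3\delta$ and $3\delta$, whose sum is at most~$\Lambda$.

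When this has been done for each source, $\log|\det D\tilde f|$ has integral at most $\Lambda+\zeta/2$ for every invariant measure, which gives the uniform bound.
\end{proof}

\subsection{The displacement function}
Let $\cT$ be the Teichm\"uller space of $(M,P)$, with its complete metric $d=\frac12\log K$. If $X$ is represented by a conformal structure~$J$, let $\alpha X$ be represented by $f^*J$ for $f\in\alpha$. Put $\delta(X)=d(X,\alpha X)$. Bers~\cite{Bers} proved that $\inf\delta=h(\alpha)$.

\begin{lem}
\label{lem:growth}
Suppose that $(M,P)$ is not exceptional, and that $\delta(X_j)$ is bounded. After passing to a subsequence,
\[\limsup_{n\to\infty}\frac1n\limsup_{j\to\infty}d(X_j,\alpha^nX_j)\le h(\alpha).\]
\end{lem}
\begin{proof}
Change the markings, replacing $\alpha$ by conjugates $\alpha_j$, and pass to a subsequence. It can then be assumed that the lengths of the curves in some multicurve~$\Gamma$, possibly empty, tend to zero, and that $X_j$ converges to a point $Y$ of the Teichm\"uller space $\cT_\Gamma$ of the complement of~$\Gamma$~\cite{Abi}. A $K$-quasiconformal map changes the lengths of closed geodesics by a factor of at most~$K$. So, for large~$j$, $\alpha_j$ preserves~$\Gamma$ and induces one of finitely many classes on its complement; assume that it always induces~$\bar\alpha$. Then $\alpha_j^nX_j$ converges to $\bar\alpha^nY$ for each~$n$.

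Minsky's product regions theorem~\cite{Min} says that, where $\Gamma$ is short, $d$ agrees up to an additive constant with the supremum metric on the product of $\cT_\Gamma$ and one upper half plane for each curve of~$\Gamma$. The coordinates in a half plane are the twist and the reciprocal of the length. Since $\alpha_j$ permutes the finitely many curves of~$\Gamma$, the points $\alpha_j^iX_j$ $(0\le i\le n)$ have uniformly comparable heights in each half plane. Consecutive points are a bounded distance apart, so the first and last are within $C\log(n+2)$ of each other. Hence
\[\limsup_{j\to\infty}d(X_j,\alpha_j^nX_j)\le d(Y,\bar\alpha^nY)+C\log(n+2).\]
Every pseudo-Anosov component of $\bar\alpha$ is conjugate to one of~$\alpha$. Bers's theorem, applied to a power of $\bar\alpha$ on each component of the complement, therefore bounds the right hand side by $nh(\alpha)+o(n)$.
\end{proof}

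\begin{lem}
\label{lem:displacement}
If $c>h(\alpha)$ then $\{X\in\cT:\delta(X)<c\}$ is path connected.
\end{lem}
\begin{proof}
In the exceptional cases $\cT$ is a point or a hyperbolic plane, and $\delta$ is convex. In the other cases, let $G:X\to X$ be the Teichm\"uller map in the class~$\alpha$, with initial and terminal quadratic differentials $q$ and $q'$ of unit norm. By Earle's theorem~\cite{Ear}, $\delta$ is $C^1$ where it is positive, and $\|d\delta\|=\|q-q'\|_{L^1}$.

It is enough to show that $\|d\delta\|$ is bounded away from zero on $\{a\le\delta\le b\}$ whenever $h(\alpha)<a<b$. For then a pseudo-gradient flow which decreases $\delta$ pushes any path in $\cT$ into $\{\delta<c\}$, and endpoints which start in that set remain in it.

Suppose instead that $\delta(X_j)\to\delta_\infty>h(\alpha)$ and $\|q_j-q_j'\|_{L^1}\to0$. The horizontal directions of $q_j$ and $q_j'$ differ by $o(1)$ outside a set of $|q_j|$-measure $o(1)$. Moreover $G_j$ carries $|q_j|$ to $|q_j'|$, and so almost preserves~$|q_j|$. Thus, for fixed~$n$, the Beltrami coefficient $\nu_j$ of $G_j^n$ is $\tanh(n\delta_\infty)\,\bar q_j/|q_j|+o(1)$ outside a set of $|q_j|$-measure $o(1)$. The Reich--Strebel inequality~\cite{GL} gives
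\[e^{-2d(X_j,\alpha^nX_j)}\le\int\frac{\bigl|1-\nu_jq_j/|q_j|\bigr|^2}{1-|\nu_j|^2}\,|q_j|=e^{-2n\delta_\infty}+o(1),\]
the integrand being bounded independently of~$j$. This contradicts Lemma~\ref{lem:growth}.
\end{proof}

\section{Proof of the flattening theorem}
\label{sec:flat}

The exponents are lowered in steps of a definite size.

\begin{prop}
\label{prop:step}
Given $0<c_0<c_1\le B$, there is $\kappa>0$ with the following property. Suppose that $f\in\Diff(M,P)$ satisfies
\[h(f)<c_0,\qquad c_1\le\Lambda(f)\le B,\qquad\Lambda(f^{-1})\le B,\]
and let $0<\eps\le1$. Then $f$ is joined, by an arc of diffeomorphisms which have entropy less than $c_0$ and are within $C^0$ distance $\eps$ of~$f$, to a diffeomorphism $F$ with
\[\Lambda(F)\le\Lambda(f)-\kappa\qquad\text{and}\qquad\Lambda(F^{-1})\le\Lambda(f^{-1})+\eps.\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
Choose $h(f)<c_0<c_1<c$ and $B>\max(c,\Lambda(f^{\pm1}))+1$. At most $\lceil B/\kappa\rceil$ applications of the proposition, with small values of~$\eps$, reduce $\Lambda(f)$ below~$c_1$. Now do the same for the inverse, with the values of $\eps$ adding to less than $c-c_1$. The result is a diffeomorphism with $\Lambda(F^{\pm1})<c$, to which Lemma~\ref{lem:metric} applies.
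\end{proof}

The rest of this section is the proof of Proposition~\ref{prop:step}.

\subsection{Constants}
Let $\theta$ be the reciprocal of a large even integer, depending only on $c_0$, $c_1$ and~$B$. Put
\[\xi=(c_1-c_0)/3,\qquad\zeta=\theta^6\le\xi,\qquad\kappa=\zeta/2,\qquad\Lambda=\Lambda(f).\]
After applying Lemma~\ref{lem:sources}, so that $\Lambda$ is now only an upper bound for $\Lambda(f)$, and then Lemma~\ref{lem:metric}, there is a metric $g$ with
\begin{equation}
\label{eq:norms}
\|Df\|\le e^{\Lambda+\zeta},\qquad\|Df^{-1}\|\le e^{\Lambda(f^{-1})+\eps/2},\qquad|\det Df^k|\le Ce^{(\Lambda+\zeta)k}.
\end{equation}
Embed $(M,g)$ isometrically in $\R^q$. Fix $\lambda$ with $\max(h(f),c_0/2)<\log\lambda<c_0$, and put $\mu=e^{\Lambda-\zeta}$, so that $\mu\ge e^{2\xi}\lambda$. Next fix a large~$r$. Finally, let $D$ tend to infinity through multiples of $\theta^{-6}$, and define
\[z=\theta^6D,\quad n=\theta^5D,\quad T=\theta^4D,\quad\eta=e^{-\theta^3D},\quad N=\theta^2D,\quad S=\theta D.\]

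All statements are for $D$ sufficiently large, and $o(1)$ refers to $D\to\infty$. {\em Constants implied by $O(\cdot)$ depend only on $c_0$, $c_1$ and~$B$.} The only further requirement on $\theta$ is that it be small compared with these constants, so that in the list $z,n,T,\log(1/\eta),N,S,D$ each term is negligible beside the next. Constants depending on $f$ or~$r$, and powers of~$D$, are absorbed by $e^{O(z)}$.

A map is called {\em $z$-tame} if, for each $j\ge0$, its derivatives of order $j$ are bounded by $e^{(j+1)O(z)}$ once $D$ is large. The term {\em $n$-tame} is defined likewise. Tameness is preserved by products, compositions and sums of $O(D)$ terms, and by reciprocals, roots and logarithms of functions which are at least $e^{-O(z)}$.

\subsection{Segments of almost maximal expansion}
Let $\Phi=(\id,f^D):M\to\R^q\times\R^q$, and introduce the metrics
\[G=g+(f^D)^*g,\qquad m=\sum_{k=0}^{D+n}\mu^{-2k}(f^k)^*g,\qquad m^\sharp=\mu^{-2(D+n+1)}(f^{D+n+1})^*g.\]
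Thus $G$ is the metric induced by~$\Phi$. The map $f$ is $e^{O(1)}$-bi-Lipschitz for both $G$ and~$m$, and
\begin{equation}
\label{eq:compare}
g\le m\le e^{O(z)}g,\qquad m\ge\mu^{-2D}G,\qquad m^\sharp\le e^{O(1)}m.
\end{equation}
The reason for introducing $m$ is the identity
\begin{equation}
\label{eq:shift}
f^*m=\mu^2(m+m^\sharp-g).
\end{equation}
It shows that $f$ is already $\mu$-Lipschitz for $m$ wherever $m^\sharp\le g$. Using the Hilbert--Schmidt norm, put
\[\Delta(x)=\Lambda D-\log\|Df^D(x)\|_{HS},\qquad U_j=\{\Delta<jz\}.\]
By \eqref{eq:norms}, $m^\sharp\le g$ outside $U_2$. The first lemma describes the geometry near the points which remain.

\begin{lem}
\label{lem:chart}
Each $x\in U_6$ is the centre of a chart $\Psi:\{|s|,|u|\le R\}\to M$, with $R=e^{-O(z)}$, having the following properties.
\begin{enumerate}[a)]
\item $s$ is one of the orthonormal exponential coordinates at~$x$, and $u$ is the composition with $f^D$ of one of those at $f^D(x)$. At the centre, $|\partial_s|_g=|Df^D\partial_u|_g=1$.
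\item For $0\le k\le D$, the maps $f^k\Psi$ and $e^{\Lambda(D-k)}\partial_u(f^k\Psi)$ are $z$-tame.
\item A connected set which contains~$x$, and whose image under $\Phi$ has diameter less than $R/2$, lies in the chart.
\item $\Delta$ is $z$-tame in the chart.
\end{enumerate}
\end{lem}
\begin{proof}
Let $v$ be the direction most expanded by $Df^D(x)$. Take exponential coordinates at each $f^k(x)$, using an oriented orthonormal frame whose first vector is along $Df^kv$. In these coordinates $f$ has the form $y\mapsto A_ky+R_k(y)$. Here $A_k$ is upper triangular, with diagonal entries $\ell_k$ and $d_k$ say, and $R_k$ vanishes to second order at~$0$ and has derivatives bounded independently of $k$ and~$D$. The product of all of the $\ell_k$ is at least $e^{\Lambda D-O(z)}$, and each is at most $e^{\Lambda+\zeta}$. Together with the bound on determinants in~\eqref{eq:norms}, this gives
\[\ell_j\cdots\ell_{k-1}=e^{\Lambda(k-j)+O(z)},\qquad d_j\cdots d_{k-1}\le e^{O(z)}\qquad(0\le j\le k\le D).\]

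Consider the linear problem $y_{k+1}=A_ky_k+w_k$, in which the second coordinate of $y_0$ is prescribed to be~$s$ and the first coordinate of $y_D$ to be~$u$. It is solved by iterating the second coordinate forwards and then the first coordinate backwards. By the estimates above, the solution operator is bounded by some $E=e^{O(z)}$, which may be taken to be at least~$e^z$. This holds for the norm $\max|y_k|$, and also, when $s=0$, for the weighted norm $\max e^{\Lambda(D-k)}|y_k|$.

Now put $w_k=R_k(y_k)$, and measure $y$ in units of $E^{-2}$ and $(s,u)$ in units of $E^{-3}/4$. The problem becomes a fixed point problem for a contraction, each of whose derivatives is bounded independently of~$D$. Its solution $y(s,u)$ is therefore $z$-tame. Let $\Psi(s,u)$ be the point with coordinates~$y_0$. The derivative $\partial_uy$ solves the linear problem with boundary values $(0,1)$ and $w_k=DR_k(y_k)\partial_uy_k$. Multiplication by $DR_k(y_k)$ is a $z$-tame family of operators of norm at most $CE^{-2}$ for the weighted norm, so $\partial_uy$ is $z$-tame in that norm. This proves~b). At the centre, $\partial_s$ and $\partial_u$ point along the two singular directions of $Df^D$, which gives~a). Part~c) holds because one of $|s|$ and $|u|$ equals $R$ at each point of the boundary of the chart.

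For d), write $A=(f^D)^*g$. In the chart,
\[\|Df^D\|_{HS}^2\det g=g_{ss}A_{uu}-2g_{su}A_{su}+g_{uu}A_{ss}.\]
The right hand side is $z$-tame, and is at least $1/2$ since its last two terms are $o(1)$. By~b), $e^{2\Lambda D}\det g$ is $z$-tame. It is at least $e^{-O(z)}$, because $\det g\ge g_{uu}/2$ by~a) and $g_{uu}\ge e^{-2\Lambda D-O(z)}$ by~\eqref{eq:norms}.
\end{proof}

In particular, changes of chart are $z$-tame, and $G$ agrees with $ds^2+du^2$ up to a factor $e^{O(z)}$. Extend the notation by putting
\[p(x)=\mu^D\min_{v\in T_xM\setminus\{0\}}|v|_m/|v|_G\ge1\qquad(x\in M).\]

\begin{lem}
\label{lem:frame}
On $U_6$ the eigenvalues of $m$ relative to $G$ are distinct. Let $e_s$ and $e_u$ be $G$-unit eigenvectors, defined up to sign, for the larger and smaller eigenvalue respectively. Then the following hold in each chart.
\begin{enumerate}[a)]
\item $e_u-\partial_u/|\partial_u|_G$ is $\mu^{-D}$ times an $n$-tame field. In particular $e_s$ and $e_u$ are $n$-tame, with first derivatives bounded by $e^{O(z)}$.
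\item $p=\mu^D|e_u|_m$ is $n$-tame and at most $e^{O(z)}$. For $0\le k\le D$, $\mu^{D-k}Df^ke_u$ is $n$-tame and has norm at most~$p$.
\item $|e_s|_g\ge e^{-O(z)}$. For $0\le k\le D$, $Df^ke_s$ and its first derivatives are bounded by $e^{O(z)}$.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma~\ref{lem:chart}~b), the coefficients $m_{ss}$, $\mu^Dm_{su}$ and $\mu^{2D}m_{uu}$ are $n$-tame. Also $m_{ss}\ge1/2$, while $m_{uu}\le\mu^{-2D}e^{O(z)}$ by~\eqref{eq:compare}. So the larger eigenvalue is $n$-tame and at least $e^{-O(z)}$. The smaller is $\mu^{-2D}p^2$, and is at most $\mu^{-2D}e^{O(z)}$. Their product is $\det m/\det G$, so $p$ is $n$-tame. The eigenvector equation shows that $e_u$ is parallel to
\[\partial_u+\frac{\mu^{-2D}p^2G_{su}-m_{su}}{m_{ss}-\mu^{-2D}p^2G_{ss}}\,\partial_s,\]
which gives~a), since $e_s$ is $G$-orthogonal to~$e_u$. It follows that $|ds(e_s)|\ge e^{-O(z)}$. The remaining statements come from Lemma~\ref{lem:chart}~b) and the definition of~$m$.
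\end{proof}

Tangent vectors over $U_6$ will be written $v=v_se_s+v_ue_u$. The local flow of $e_u$ is denoted by $\phi^t$, and differentiation along it by $e_u\cdot{}$. Put $\eta_1=e^{-\xi n}$. For $|t|\le\eta_1$, Lemma~\ref{lem:frame}~a) and the variational equations show that $\phi^t$ is $n$-tame, that $D\phi^te_s=e_s+o(1)$, and that $\Delta$ changes by $o(1)$.

\subsection{The perturbation}
Let $\chi$ be a fixed smooth function of $\Delta/z$, with values in $[0,1]$, equal to $1$ on $U_2$ and to $0$ outside~$U_3$. For $0\le\sigma\le1$ put
\[m_\sigma=m+\sigma\chi m^\sharp,\qquad p_\sigma=\mu^D|e_u|_{m_\sigma},\qquad\beta=p_\sigma-p\ge0.\]
The plan is to find a diffeomorphism which is almost an isometry from $m$ to $m_\sigma$. This is possible because, entropy being smaller than~$\Lambda$, the extra length is small on average along the flow lines. All estimates below are uniform in~$\sigma$.

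\begin{lem}
\label{lem:excess}
If $x\in U_5$ then $\int_{-\eta_1}^{\eta_1}\beta(\phi^tx)\,dt\le\eta_1^2$.
\end{lem}
\begin{proof}
Since $\beta\le\mu^D|e_u|_{m^\sharp}$, the integral is at most $\mu^{-n-1}$ times the length of the image of the flow segment under $f^{D+n+1}$. By Lemma~\ref{lem:frame}~a), the segment is within $C^1$ distance $\mu^{-D}e^{O(n)}$ of a segment of the coordinate line $s=0$. Replacing one by the other changes this length by $o(1)$. The image of the coordinate segment under $f^D$ has size at most $1$, because $f^D\Psi$ is $z$-tame and the segment has length $O(\eta_1)$. By Theorem~\ref{thm:known}~b), the length is at most $e^{c_0n}$. Finally $e^{c_0}/\mu\le e^{-2\xi}$.
\end{proof}

Let $\cK$ be an odd function supported in $(-\eta_1,\eta_1)$ and smooth on each side of~$0$, with $\cK(0^+)=1/2$, $|\cK|\le1$ and $|\cK'|\le2/\eta_1$. Define
\[b(x)=\int\cK(t)\,\beta(\phi^tx)\,dt.\]
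Integration by parts and Lemma~\ref{lem:excess} give
\begin{equation}
\label{eq:b}
b=O(\eta_1^2),\qquad e_u\cdot b=-\beta+O(\eta_1).
\end{equation}
For each $x\in P$ with $\Delta(x)\le3z+1$, subtract from $b$ the product of $b(x)$ and a standard bump function of radius $\eta_1$ in the chart at~$x$. Then $b$ vanishes on~$P$, is $n$-tame, is supported in~$U_4$, and still satisfies~\eqref{eq:b}. Define $\tau$ and $\rho=\rho_\sigma$ by
\[\int_0^{\tau(x)}p_\sigma(\phi^tx)\,dt=b(x),\qquad\rho(x)=\phi^{\tau(x)}(x).\]
Since $p_\sigma\ge1$, the function $\tau$ is $n$-tame and is $O(\eta_1^2)$. Reversing $e_u$ reverses $b$ and~$\tau$, so $\rho$ is a well defined smooth map of~$M$, supported in~$U_4$ and $n$-tame in the charts. Differentiating the definition of $\tau$ along the flow, and using~\eqref{eq:b}, gives
\begin{equation}
\label{eq:moser}
p_\sigma(\rho x)\,(1+e_u\cdot\tau)=p(x)+O(\eta_1).
\end{equation}
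The derivative of $\rho$ is triangular:
\begin{equation}
\label{eq:Drho}
D\rho\,e_u=(1+e_u\cdot\tau)\,e_u,\qquad D\rho\,e_s=(1+o(1))\,e_s+\varrho\,e_u,\qquad|\varrho|\le e^{O(n)}.
\end{equation}
Thus $\rho_\sigma$ is a local diffeomorphism. It depends smoothly on $\sigma$, and $\rho_0=\id$, so it is a diffeomorphism. It fixes $P$, and by Lemma~\ref{lem:frame}~b) it moves points by at most $\mu^{-D}e^{O(z)}$. The arc required by the proposition is
\[F_\sigma=f\circ\rho_\sigma\qquad(0\le\sigma\le1).\]

\subsection{The Lyapunov exponents}

\begin{lem}
\label{lem:isometry}
$|D\rho\,v|_{m_\sigma}=(1+o(1))|v|_m$ for all tangent vectors~$v$. In particular, $F_\sigma$ is $e^{O(1)}$-bi-Lipschitz for~$m$.
\end{lem}
\begin{proof}
Only points of $U_4$ need be considered. For $v=e_u$ the statement is~\eqref{eq:moser}. By Lemma~\ref{lem:frame}~c), $|e_s|_m$ is at least $e^{-O(z)}$ and has derivative at most $e^{O(z)}$, so it changes by a factor $1+o(1)$ between $x$ and~$\rho x$. Both $|e_s|_{m^\sharp}$ and $|\varrho\,e_u|_{m_\sigma}$ are at most $\mu^{-D}e^{O(n)}$, and so are negligible beside $|e_s|_m$. The statement for $e_s$ follows. So does the fact that the $m$-orthogonal pair $e_s,e_u$ is sent to a pair whose $m_\sigma$-angle is $\pi/2+o(1)$.
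\end{proof}

\begin{lem}
\label{lem:exponents}
$\Lambda(F_1)\le\Lambda-\kappa$ and $\Lambda(F_1^{-1})\le\Lambda(f^{-1})+\eps$.
\end{lem}
\begin{proof}
Since $m^\sharp\le g$ wherever $\chi<1$, equation~\eqref{eq:shift} gives $f^*m\le\mu^2m_1$. By Lemma~\ref{lem:isometry}, $F_1$ is $(1+o(1))\mu$-Lipschitz for~$m$. This proves the first inequality.

For the second, let $L=e^{\Lambda(f^{-1})+\eps/2}$ and $Y=\mu^2L^2>1$. Given a vector~$w$, put $t_k=\mu^{-2k}|Df^kw|^2$ and $\Sigma=t_1+\dots+t_{D+n+1}$. Then $t_k\ge Y^{-k}t_0$, so that $t_0\le(1+o(1))(Y-1)\Sigma$. Hence
\[|w|_{m_1}^2\le t_0+\Sigma\le(1+o(1))Y\Sigma=(1+o(1))L^2|Df\,w|_m^2.\]
By Lemma~\ref{lem:isometry} again, $F_1^{-1}$ is $(1+o(1))L$-Lipschitz for~$m$.
\end{proof}

\subsection{The entropy}
It remains to show that $F=F_\sigma$ has entropy less than~$c_0$. The idea is that $\rho$ does little more than reparameterize a curve, except near points where the curve is tangent to~$e_s$. Such points are rare, because the curve has not been expanding there for a long time.

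From now on, a {\em piece} of a curve $\gamma$ in $M$ means an $\eta$-piece of $\Phi\circ\gamma$. Choose $K=e^{O(n)}$ larger than $2p$, $1/|e_s|_g$, $|\varrho|$ and $|Df^D\partial_s|$ throughout~$U_6$. For $x\in M$, $w=(w_1,w_2)\in\R^q\times\R^q$ and $v\in T_xM$, put
\[\|w\|_x=K^3|w_1|+\min(p(x),K)\,|w_2|,\qquad\|v\|=\|D\Phi\,v\|_x.\]
These norms agree with the Euclidean norm and with $|\cdot|_G$ respectively, up to a factor $e^{O(n)}$.

\begin{lem}
\label{lem:block}
\mbox{}
\begin{enumerate}[a)]
\item $f$ and $\rho$ are $e^{O(1)}$-bi-Lipschitz for $\|\cdot\|$.
\item If $\Phi\psi$ has size at most $\eta$, then $\Phi F^t\psi$ and $\Phi\rho F^t\psi$ have size at most $\eta e^{O(t+n)}$ for $0\le t\le T$.
\end{enumerate}
\end{lem}
\begin{proof}
a) For $f$, this holds because $p(fx)/p(x)=e^{O(1)}$. On $U_6$, Lemma~\ref{lem:frame} shows that $\|v\|$ is within a bounded factor of
\[K^3|e_s|_g\,|v_s|+p\,|v_u|.\]
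For this norm, the triangular matrix~\eqref{eq:Drho} has diagonal entries $1+o(1)$ and $e^{O(1)}$, by~\eqref{eq:moser} and~\eqref{eq:compare}. Its off-diagonal entry is at most~$1$, by the choice of~$K$.

b) Each of the maps $f$ and $\rho$ will be extended to the ambient space near the orbit of $\Phi\psi(0)$. For $f$, use $f\times f$ preceded by the nearest point retraction onto $M\times M$. For $\rho$, suppose that the curve to which it is to be applied passes through~$x$, and that its image under $\Phi$ has diameter at most $e^{-n}$. If the curve misses the support of~$\rho$, use the identity. If not, then Lemma~\ref{lem:chart}~c) and~d) show that $x\in U_5$ and that the curve lies in the chart at~$x$. In that case use
\[(y_1,y_2)\longmapsto\Phi\rho\Psi\bigl(s(y_1),u(y_2)\bigr),\]
where the two exponential coordinates have been extended by the nearest point retraction. At the centre of the chart, $\|\partial_s\|\le2K^3$ and $\|\partial_u\|\le2p(x)$. By~a), the derivative of the extension at $\Phi(x)$ therefore has norm $e^{O(1)}$ from $\|\cdot\|_x$ to $\|\cdot\|_{\rho x}$.

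In every case, then, the curve is acted on by an $n$-tame map whose derivative at the reference point has norm $e^{O(1)}$. Measure sizes using the norms $\|\cdot\|_x$ along the reference orbit. While the size is less than $e^{-Cn}$, for a suitable $C=O(1)$, the nonlinear terms in the chain rule are negligible, and each step multiplies the size by $e^{O(1)}$. The initial size is at most $\eta e^{O(n)}$, and $\eta e^{O(T)}<e^{-Cn}$, so this continues for $T$ steps.
\end{proof}

Let $\gamma$ be a smooth immersed curve. A {\em tip} of $\gamma$ is a parameter at which $\gamma$ lies in the support of $\rho$ and is tangent to~$e_s$. Let $Q(\gamma)$ be the least number of pieces which cover~$\gamma$, and $Z(\gamma)$ the least number which cover its tips. Define
\[|v|_V=\sum_{k=0}^{D+N}\lambda^{-k}|Df^kv|,\qquad V(\gamma)=\int|\gamma'|_V.\]

\begin{lem}
\label{lem:slide}
$V(\rho\gamma)\le(1+o(1))V(\gamma)+\lambda^{-D}e^{O(N)}(Z(\gamma)+1)$.
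\end{lem}
\begin{proof}
Work on $U_5$, and put $W=|e_u|_V$. By Lemma~\ref{lem:frame}~b), $W\ge\lambda^{-D}/2$, while $W$ and its first derivatives are at most $\lambda^{-D}e^{O(N)}$. The terms with $k\le D/2$ contribute at most $\lambda^{-D}(\lambda/\mu)^{D/2}e^{O(z)}=o(W)$ to~$W$. By Lemma~\ref{lem:frame}~c), $|e_s|_V$ is at least $e^{-O(z)}$, and changes by a factor $1+o(1)$ under~$\rho$. The terms with $k>D/2$ contribute at most $\lambda^{-D/2}e^{O(N)}=o(|e_s|_V)$ to it. Thus the two directions are carried by different terms of the sum, and
\[|v|_V=(1+o(1))\bigl(|v_s|\,|e_s|_V+|v_u|\,W\bigr).\]

Let $H(x)=\int_0^{\tau(x)}W(\phi^tx)\,dt$. This changes sign with $e_u$ and vanishes off the support of~$\rho$. Both $H$ and $dH$ are bounded by $\lambda^{-D}e^{O(N)}$, and
\[e_u\cdot H=(1+e_u\cdot\tau)\,W(\rho x)-W(x).\]
Both $\varrho W$ and $dH(e_s)$ are negligible beside $|e_s|_V$. So~\eqref{eq:Drho} gives
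\[|D\rho\,v|_V\le(1+o(1))|v|_V+\sgn(v_u)\,dH(v),\]
and this holds on all of $M$ if the last term is taken to be zero outside~$U_5$.

Integrate along~$\gamma$. On each of the $Z(\gamma)$ pieces which cover the tips, the last term contributes at most $\lambda^{-D}e^{O(N)}$, since a piece has $G$-length at most~$\eta$. There are at most $Z(\gamma)+1$ complementary intervals. On each of them $v_u$ does not vanish in the support of~$\rho$, so $e_u$ can be oriented to make it positive there. The last term is then the derivative of $H\circ\gamma$, and contributes at most $2\sup|H|$.
\end{proof}

Write $\gamma_t=F^t\gamma$, and let $V_t$, $Q_t$ and $Z_t$ denote $V(\gamma_t)$, $Q(\gamma_t)$ and $Z(\gamma_t)$.

\begin{lem}
\label{lem:recursion}
If $r$ is large enough then, for all~$t$ (with $t\ge S$ in the last line),
\begin{align}
V_{t+1}&\le(\lambda+o(1))V_t+\lambda^{-D}\bigl(\lambda^{-N/2}Q_t+e^{O(N)}(Z_t+1)\bigr),\label{eq:V}\\
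Q_{t+T}&\le\lambda^{T/2}Q_t+C_r\eta^{-1}\lambda^DV_{t+T},\label{eq:Q}\\
Z_t&\le\lambda^{S/2}Q_{t-S}+e^{O(S)}\max_{0\le j\le S}V_{t-j}.\label{eq:Z}
\end{align}
\end{lem}
\begin{proof}
Let $\hat\gamma=\rho\gamma_t$. By the definition of $V$,
\[V_{t+1}=V(f\hat\gamma)\le\lambda V(\hat\gamma)+\lambda^{-D-N}\len(f^{D+N+1}\hat\gamma).\]
Choose $\eps'>0$ with $e^{h(f)+2\eps'}<\lambda$. By Lemma~\ref{lem:block}~b), $f^D\hat\gamma$ is covered by $Q_t$ intervals on which its size is $o(1)$. Apply Lemma~\ref{lem:far} to this curve, with $\eps'$ in place of $\eps$, $j=N/2$ and $k=N/2+1$. This gives
\[\len(f^{D+N+1}\hat\gamma)\le o(\lambda^{N/2})\bigl(Q_t+\lambda^{D+N/2}V(\hat\gamma)\bigr).\]
Together with Lemma~\ref{lem:slide}, this proves~\eqref{eq:V}.

For \eqref{eq:Q}, apply Lemma~\ref{lem:block}~b) and then Lemma~\ref{lem:cut}~a) to each piece of~$\gamma_t$. If $r$ is large then $C_re^{O(T)/r}\le\lambda^{T/2}$, and the length of $\Phi\gamma_{t+T}$ is at most $2\lambda^DV_{t+T}$.

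For \eqref{eq:Z}, let $v$ be the tangent vector to $\gamma_t$ at a tip, and put $v_j=DF^{-j}v$ for $0\le j\le S$. Since $v$ is parallel to $e_s$, $\|v\|\le e^{O(n)}|v|_g$. By Lemma~\ref{lem:block}~a), $\|v_j\|\le e^{O(j)}\|v\|$. By Lemma~\ref{lem:isometry} and~\eqref{eq:compare}, $|v|_g\le e^{O(j+z)}|v_j|_g$. Hence
\[|Df^Dv_j|\le K_1|v_j|_g,\qquad\text{where }K_1=e^{O(S)}.\]
Start with the $Q_{t-S}$ pieces of $\gamma_{t-S}$, and advance $T$ steps at a time, covering only the parameters which are tips of~$\gamma_t$. By the last inequality, Lemma~\ref{lem:cut}~b) applies at each stage, with the constant~$K_1$ and with $\psi_1$ the first component of~$\Phi$. If $r$ is large then $C_r(e^{O(T)}K_1)^{1/r}\le\lambda^{T/2}$. So the stage which ends at time $t-j$ multiplies the number of pieces by at most $\lambda^{T/2}$, and adds at most $C_rK_1\eta^{-1}\len(\gamma_{t-j})$. Since $\len(\gamma_{t-j})\le V_{t-j}$, this proves~\eqref{eq:Z}.
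\end{proof}

Observe that the last term of~\eqref{eq:Z} has no factor $\lambda^D$, in contrast to the last term of~\eqref{eq:Q}. This is the sense in which tips are rare.

\begin{proof}[Proof of Proposition~\ref{prop:step}]
In view of Lemma~\ref{lem:exponents}, only the entropy remains to be bounded. Fix $\lambda'$ with $\lambda<\lambda'<e^{c_0}$. Given a smooth embedded curve $\gamma$, choose $A\ge1$ such that
\[V_t\le A\lambda'^{\,t}\qquad\text{and}\qquad Q_t\le A\eta^{-2}\lambda^D\lambda'^{\,t}\]
for $t\le S$. Suppose that these inequalities hold up to some time $t\ge S$. Then \eqref{eq:V} and~\eqref{eq:Z} give
\[V_{t+1}\le A\lambda'^{\,t}\Bigl(\lambda+o(1)+\eta^{-2}\lambda^{-N/2}+e^{O(N)}\eta^{-2}\lambda^{-S/2}+e^{O(S)}\lambda^{-D}\Bigr).\]
Since $\log\lambda>c_0/2$, the last three terms tend to zero by the choice of~$\theta$. So $V_{t+1}\le A\lambda'^{\,t+1}$. Now \eqref{eq:Q} gives
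\[Q_{t+1}\le A\eta^{-2}\lambda^D\lambda'^{\,t+1}\bigl(\lambda^{-T/2}+C_r\eta\bigr),\]
and the bracket is less than~$1$. The size of $D$ needed for this does not depend on $\gamma$, $t$ or~$\sigma$. Thus $\len(F^t\gamma)\le A\lambda'^{\,t}$ for all~$t$, and $h(F_\sigma)\le\log\lambda'<c_0$ by Theorem~\ref{thm:known}~c).
\end{proof}

\section{Proof of the main theorem}
\label{sec:proof}

\subsection{Quasiconformal diffeomorphisms}
The conformal structures on a tangent plane form a hyperbolic plane. Let $\dist(J,J')$ be the essential supremum of the pointwise distance between two measurable structures on~$M$, normalized so that the identity from $J$ to $J'$ has dilatation $e^{2\dist(J,J')}$. Write $[J]$ for the class of $J$ in~$\cT$. The projection $J\mapsto[J]$ from smooth structures to $\cT$ is a fibre bundle with connected fibres, and conformal diffeomorphisms between smooth structures depend continuously on those structures~\cite{EE,ES}.

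For $J$ smooth and $Y\in\cT$, let $E(J,Y)$ be the structure in the class $Y$ given by the Teichm\"uller map from~$J$. Thus $\dist(J,E(J,Y))=d([J],Y)$. Its Beltrami coefficient has the form $k\bar q/|q|$, and depends continuously on $(J,Y)$ for convergence in measure. Conversely, convergence in measure of uniformly bounded structures implies convergence in~$\cT$~\cite{GL}.

\begin{proof}[Proof of Theorem~\ref{thm:qc}]
Call a pair $(J,J')$ {\em admissible} if $J$ is smooth, $\dist(J,J')<c$, and $[J']=\alpha[J]$. An element $f$ of $\cQ_c(\alpha)$ gives a smooth admissible pair $(J,f^*J)$. Conversely, a smooth admissible pair determines such an~$f$, which varies continuously with the pair. In the exceptional cases $f$ is determined only up to a connected group of conformal automorphisms, and this is harmless. It is therefore enough to join any two smooth admissible pairs by a path of smooth admissible pairs.

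First allow $J'$ to be measurable, and to vary continuously in measure. Given a smooth admissible pair $(J,J')$, put $c'=\dist(J,J')$. Let $J_t$ be the smooth structure which lies, at each point, a fraction $t$ of the way along the geodesic from $J$ to~$J'$. Then $\dist(J,J_t)\le tc'$ and $d([J_t],[J'])\le(1-t)c'$. Hence
\[t\longmapsto\bigl(J,E(J_t,[J'])\bigr)\]
is a path of admissible pairs from $(J,E(J,\alpha[J]))$ to $(J,J')$. Any two admissible pairs of the form $(J,E(J,\alpha[J]))$ are joined by a path of pairs of the same form, obtained by lifting a path given by Lemma~\ref{lem:displacement}. So the two given pairs are joined by a path $(J(t),J'(t))$ of admissible pairs, along which the distance is bounded by a constant less than~$c$.

Now smooth this path. Mollify the Beltrami coefficient of $J'(t)$ relative to $J(t)$, using a partition of unity and local unitary trivializations. This does not increase its supremum norm, and can be arranged not to alter the two endpoints, which are already smooth. The result is a path of smooth structures $J''(t)$, uniformly as close to $J'(t)$ in measure as required. Then $[J''(t)]$ is uniformly close to $\alpha[J(t)]$. By local triviality of the bundle, there is a path $\tilde J(t)$, uniformly close to $J(t)$ and with the same endpoints, such that $\alpha[\tilde J(t)]=[J''(t)]$. The pairs $(\tilde J(t),J''(t))$ are smooth and admissible.

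The same smoothing, applied to a single pair $(J,E(J,\alpha[J]))$ with $\delta([J])<c$, shows that $\cQ_c(\alpha)$ is non-empty.
\end{proof}

\begin{cor}
\label{cor:sublevel}
If $c>h(\alpha)$ then $\{f\in\alpha:h(f)<c\}$ is non-empty and path connected.
\end{cor}
\begin{proof}
This set contains $\cQ_c(\alpha)$ by Theorem~\ref{thm:known}~d). By Theorem~\ref{thm:flat}, each of its elements is joined within it to an element of $\cQ_c(\alpha)$.
\end{proof}

\subsection{Lower bounds on entropy}
Keeping the entropy above a given level is much easier.

\begin{lem}
\label{lem:superlevel}
For every $a\in\R$, the set $\{f\in\alpha:h(f)>a\}$ is non-empty and path connected.
\end{lem}
\begin{proof}
Any element of $\alpha$ can be isotoped to be the identity on a small disc, in which a horseshoe of large entropy can then be inserted. So the set is non-empty. For connectedness it can be assumed that $a\ge0$. Let $f_0$ and $f_1$ be in the set, with invariant Cantor sets $C_0$ and $C_1$ of entropy greater than~$a$, and join them by some arc in~$\alpha$. Let $U$ be a small closed disc disjoint from $P\cup C_0\cup C_1$.

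Since $C_i\cup P$ is compact and totally disconnected, there is an isotopy supported away from it which carries $f_i|_U$ back to the inclusion. This joins $f_i$, without disturbing~$C_i$, to a diffeomorphism $g_i$ which is the identity on~$U$. The resulting arc from $g_0$ to $g_1$ restricts to a loop of embeddings of $U$ in $M\setminus P$. Such a loop is determined up to homotopy by a loop in the frame bundle of $M\setminus P$, and every loop of frames can be homotoped off~$C_1$. After shrinking $U$ and changing the isotopy for~$f_1$, the loop can therefore be assumed to be null-homotopic. By the isotopy extension theorem with parameters, $g_0$ and $g_1$ are then joined by an arc $g_t$ of diffeomorphisms which are the identity on~$U$.

Let $\psi_s$ be an isotopy, supported in~$U$, from the identity to a diffeomorphism of entropy greater than~$a$. The three arcs $g_0\psi_s$, $g_t\psi_1$ and $g_1\psi_{1-s}$ have entropy greater than $a$ throughout, and together they join $g_0$ to~$g_1$.
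\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $I=(a,b)$, and put $\mathcal A=\{f\in\alpha:h(f)<b\}$ and $\mathcal B=\{f\in\alpha:h(f)>a\}$. These sets are open, and cover~$\alpha$. They are non-empty and path connected by Corollary~\ref{cor:sublevel} and Lemma~\ref{lem:superlevel}, and they intersect because $\alpha$ is connected. The Mayer--Vietoris sequence
\[H_1(\mathcal A)\oplus H_1(\mathcal B)\longrightarrow H_1(\alpha)\longrightarrow\widetilde H_0(\mathcal A\cap\mathcal B)\longrightarrow0\]
shows that it is enough to prove that $H_1(\mathcal A)\to H_1(\alpha)$ is surjective.

If $(M,P)$ is not exceptional then $\alpha$ is contractible~\cite{EE,ES,Sma}. If it is exceptional, then $\alpha$ has the homotopy type of a compact family of rotations of the sphere, or of affine maps of the torus, which it contains. All members of this family have entropy $h(\alpha)<b$, and so lie in~$\mathcal A$.
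\end{proof}

\section{Applications}
\label{sec:applications}

\subsection{Simplifying a diffeomorphism}
Corollary~\ref{cor:monotone}, read backwards, says that any $f\in\alpha$ can be smoothly deformed to any less entropic element of~$\alpha$, without the entropy ever rising by more than~$\eps$. For example, a diffeomorphism of zero entropy which is isotopic to the identity can be joined to the identity through diffeomorphisms of entropy less than~$\eps$.

Since $P$ may be any finite invariant set of~$f$, the deformation can be made to preserve any finite collection of periodic orbits. It can be continued until the entropy is within $\eps$ of the Nielsen--Thurston bound for that collection.

\subsection{Creating a horseshoe}
Regard Smale's horseshoe as a diffeomorphism of the sphere with a source at~$\infty$. A periodic orbit $R$ of a diffeomorphism fixing $\infty$ has a braid type~$\beta$, whose entropy $h(\beta)$ is that of the mapping class relative to $R\cup\{\infty\}$. Write $\beta\le\beta'$ if $\beta'$ forces~$\beta$. An orbit of braid type $\beta$ cannot be present until the entropy has reached $h(\beta)$. The last result shows that, along any finite chain in the forcing order, all of these bounds can be approached within a single almost monotone smooth family.

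\begin{cor}
\label{cor:horseshoe}
Let $\beta_1\le\dots\le\beta_k$ be pseudo-Anosov braid types of the horseshoe, and let $\eps>0$. There is a smooth $\eps$-monotone arc $\{f_t\}$ from the identity to the horseshoe, and there are times $t_1\le\dots\le t_k$, such that
\begin{enumerate}[a)]
\item $h(f_{t_j})<h(\beta_j)+\eps$, and
\item $f_t$ has a periodic orbit of braid type $\beta_j$ for every $t\ge t_j$.
\end{enumerate}
\end{cor}
\begin{proof}
Let $g_{k+1}$ be the horseshoe, and work downwards. Suppose that $g_{j+1}$ has an orbit $R_j$ of braid type~$\beta_j$. By Theorem~\ref{thm:main} there is $g_j$, in the mapping class of $g_{j+1}$ relative to $R_j\cup\{\infty\}$, with $h(g_j)\le h(g_{j+1})$ and $h(g_j)<h(\beta_j)+\eps$. If $j>1$ then forcing provides $g_j$ with an orbit $R_{j-1}$ of braid type $\beta_{j-1}$. Finally, let $g_0$ be the identity and $R_0$ be empty.

By Corollary~\ref{cor:monotone}, $g_j$ is joined to $g_{j+1}$ by an $\eps/2$-monotone arc which preserves $R_j\cup\{\infty\}$. The concatenation of these arcs is $\eps$-monotone, and can be reparameterized to be smooth. Let $t_j$ be the time at which it reaches~$g_j$. At all later times there is an orbit of braid type $\beta_i$ for some $i\ge j$, and hence one of braid type~$\beta_j$.
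\end{proof}

\begin{example}
Let $w$ be a lone decoration in the sense of~\cite{dCH2}, and let $q_1>\dots>q_k$ be heights, less than the scope of $w$, for which the horseshoe orbits $P^w_{q_j}$ are pseudo-Anosov. By the main theorem of~\cite{dCH2}, these orbits form a chain in the forcing order. So the horseshoe can be created smoothly and $\eps$-monotonically, in such a way that each of their braid types has appeared for good before the entropy exceeds $h(P^w_{q_j})+2\eps$.
\end{example}

\end{document}
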